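\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Euler hydrodynamics of non-attractive lattice gases]{Euler hydrodynamics of non-attractive lattice gases in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study speed change exclusion processes on $\Z^d$, $d\ge2$, with local rates and Bernoulli invariant measures, whose macroscopic flux is a fixed vector times a convex or concave function of the density. We prove that in the Euler scaling the density converges to the entropy solution for all times, through shocks, and that deviations have probability exponentially small in the volume. The rates are fixed: attractiveness is not assumed and no viscosity is added. The proof establishes a local form of the second law of thermodynamics in tubes of diffusive width along the flux, and shows that in such tubes this one entropy inequality implies all the others.
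\end{abstract}

\maketitle

\section{Introduction}

The density of a driven lattice gas on $\Z^d$ is commonly modelled by a conservation law with viscosity and noise,
\begin{equation}\label{spde}
\partial_t\rho+\nabla\cdot j(\rho)=\nabla\cdot D\nabla\rho+\nabla\cdot\sqrt D\,\xi .
\end{equation}
Quastel and Valk\'o \cite{QV} list the scaling limits that \eqref{spde} suggests, and prove superdiffusivity in equilibrium, wherever it is predicted, for a general class of lattice gases. The present paper concerns the same class far from equilibrium, and the first item on their list, the law of large numbers. We begin with the heuristics, in which two scalings play a role.

\underline{Euler scaling.} If space and time are both measured in units of $N$, the right side of \eqref{spde} formally disappears as $N\to\infty$, leaving
\begin{equation}\label{claw}
\partial_t\rho+\nabla\cdot j(\rho)=0 .
\end{equation}
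Solutions develop shocks, after which weak solutions are not unique. By Kruzhkov's theorem \cite{Kr}, for each bounded initial profile there is exactly one bounded $\rho\in C([0,\infty);L^1_{loc})$ with
\begin{equation}\label{kruz}
\partial_t|\rho-k|+\nabla\cdot\big(\operatorname{sgn}(\rho-k)(j(\rho)-j(k))\big)\le0\qquad\text{for all }k\in\R .
\end{equation}
This is the entropy solution, and the expectation recorded in \cite{QV} is that asymmetric particle systems select it quite generally. The difficulty is that \eqref{kruz} asks for the dissipation of every convex function of the density, whereas statistical mechanics provides only one,
\[
s(\rho)=\rho\log\rho+(1-\rho)\log(1-\rho).
\]

\underline{Tube scaling.} Suppose that $j(\rho)=f(\rho)e_1$. Measure time and the first coordinate $x$ in units of $N$, and the other coordinates $y$ in units of $\sqrt N$. The noise again disappears, but the transverse viscosity survives:
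\[
\partial_t\rho+\partial_xf(\rho)=\nabla_y\cdot D\nabla_y\rho .
\]
So lanes of different densities and of width $\sqrt N$ live for times of order $N$. They are invisible on the Euler scale, and they change the mean current. The second law on the Euler scale does not prevent a shock from producing them. To see this, take $f(\rho)=\rho^2/2$ and the standing shock from $1$ to $-1$, and fill the wedge $|x|<at$ with equal proportions of lanes in which $\rho=\pm\sqrt{1+2a}$. The transverse averages satisfy the conservation law, and they dissipate the entropy $\rho^2/2$ as long as $a^2\le1/3$. Any proof in dimension $d\ge2$ has to exclude this behaviour.

We prove that if the flux has a fixed direction and is convex or concave, then in every dimension $d\ge2$ the lattice gases of \cite{QV} do converge to the entropy solution. We derive the second law in the tube scaling, with the exact transverse entropy flux. We then show that in a tube it forces the dissipation of all convex entropies, and only afterwards do we average over tubes.

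For attractive systems, the exclusion and zero range processes among them, the hydrodynamic limit on $\Z^d$ is a theorem of Rezakhanlou \cite{R}. There a monotone coupling gives a microscopic version of \eqref{kruz}. Monotonicity is also the basis of the one dimensional results \cite{S,BGRS}. Without it, Yau's relative entropy method \cite{Y} applies until the first shock. Fritz and his coauthors \cite{F,FT,FN} went past shocks by compensated compactness, in one dimension, after speeding up the symmetric part of the dynamics by a power of $N$. We know of no earlier result past shocks for non-attractive lattice gases with fixed local rates in $d\ge2$. The recent limit theorems in two dimensions \cite{CMT,M} concern fluctuations around a constant density.

Several of our tools have precedents. Local equilibrium is obtained from the entropy production bound of Guo, Papanicolaou and Varadhan \cite{GPV}. Entropies of marginals were used to study the macroscopic entropy of the one dimensional exclusion process by Kosygina \cite{Ko} and, under tilted path measures, by Jensen and Varadhan \cite{J,V04}. Our decomposition of the generator is a relative of Varadhan's cycle decomposition \cite{V95} and of the reduction lemmas of \cite{QV}. Compactness comes from Tartar's determinant \cite{T}, through an interaction functional of the kind used in \cite{GP}. For weak solutions of a one dimensional equation with convex flux, the sufficiency of a single entropy is due to Panov \cite{P}, with other proofs in \cite{DOW,KV}. Those results do not allow for a transverse current, and ours is only known to be square integrable. We give a different argument, based on one-sided averages, which does allow for it.

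\section{Model and main results}

The state space is $\{0,1\}^{\Z^d}$. We write $(\tau_z\eta)_w=\eta_{z+w}$, and $\eta^{z,w}$ for $\eta$ with the occupation variables at $z$ and $w$ exchanged. For a local function $W$ put $W_z=W\circ\tau_z$, and for any family $(W_z)$ put $\nabla_iW_z=W_{z+e_i}-W_z$. The generator is $L=\sum_zL_z$, where
\[
L_zF(\eta)=\sum_hc(h,\tau_z\eta)\,\eta_z(1-\eta_{z+h})\big(F(\eta^{z,z+h})-F(\eta)\big).
\]
The first three assumptions are those of \cite{QV}.

{\it Locality.} Each $c(h,\cdot)\ge0$ is a local function not involving $\eta_0,\eta_h$, and all but finitely many of them vanish.

{\it Divergence condition.} For some local functions $W^1,\dots,W^d$,
\begin{equation}\label{div}
\sum_hc(h,\eta)(\eta_h-\eta_0)=\sum_{i=1}^d\nabla_iW^i_0 .
\end{equation}

{\it Coercivity.} The vectors $h$ such that $c(h,\eta)+c(-h,\tau_h\eta)>0$ for every $\eta$ generate $\Z^d$.

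Condition \eqref{div} makes the Bernoulli measures $\pi_\rho$ invariant. Denote their expectations by $E_\rho$ and let $\chi(\rho)=\rho(1-\rho)$. The macroscopic flux is the polynomial
\[
j(\rho)=\chi(\rho)\sum_hh\,E_\rho c(h,\cdot).
\]

{\it Flux condition.} We have $j(\rho)=f(\rho)v$, where $v\in\R^d\setminus\{0\}$ and $f\not\equiv0$ is convex or concave on $[0,1]$.

Here are some examples.
\begin{enumerate}
\item An irreducible finite range exclusion process with non-zero drift satisfies all four conditions, with $f=\chi$.
\item If the rates are invariant under the reflections $z_i\mapsto-z_i$, $i\ge2$, then $j=fe_1$. The flux condition then only concerns the shape of $f$.
\item Let $c(h,\eta)=p(h)(1+\beta\eta_{-h}+\beta\eta_{2h})$, with $p$ a jump law as in (1). These rates are of a type given in \cite{QV}. Here $v=\sum hp(h)$ and $f=\chi(\rho)(1+2\beta\rho)$, which is concave for $-\frac14\le\beta\le\frac12$. For nearest neighbour $p$ with $p(e_1)>0$ the process is not attractive unless $\beta=0$. Indeed, start from a single particle at $0$. If $\beta<0$, an extra particle at $-e_1$ lowers the rate at which $e_1$ is filled. If $\beta>0$, an extra particle at $2e_1$ raises the rate at which $0$ is emptied.
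\end{enumerate}

For an integer $\ell$, tile $\R^d$ by translates of $[0,\ell)^d$, and let $\eta^{(\ell)}(X)$ be the density of particles in the tile containing $X$.

\begin{theorem}\label{main}
Let $d\ge2$ and assume the four conditions above. Let $\rho_0:\R^d\to[0,1]$ be measurable and let $\rho$ be the entropy solution of \eqref{claw} with initial value $\rho_0$. Let $\PP_N$ be the law of the process started from a configuration $\eta_N$ such that, for some integers $m_N=o(\sqrt N)$,
\begin{equation}\label{init}
\eta_N^{(m_N)}(N\,\cdot)\to\rho_0\qquad\text{in }L^1_{loc}(\R^d).
\end{equation}
Then the following hold for all $t,R>0$.
\begin{enumerate}
\item[(a)] For every $\delta>0$ and all integers $\ell_N\to\infty$ with $\ell_N=o(N)$,
\[
\limsup_{N\to\infty}\frac1{N^d}\log\PP_N\Big(\int_{[-R,R]^d}\big|\eta(Nt)^{(\ell_N)}(NX)-\rho(t,X)\big|\,dX>\delta\Big)<0 .
\]
\item[(b)] The Shannon entropy of the restriction of $\eta(Nt)$ to $[-RN,RN]^d$, divided by $N^d$, converges to $-\int_{[-R,R]^d}s(\rho(t,X))\,dX$.
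\end{enumerate}
\end{theorem}

\begin{remark}
If $\eta_N$ is random and \eqref{init} holds in probability, then (a) gives convergence in probability, by conditioning on $\eta_N$ along almost surely convergent subsequences. This covers product measures with a slowly varying density. The restriction $m_N=o(\sqrt N)$ rules out lanes in the initial state.

A non-zero flux satisfies our condition exactly when $n\cdot j$ is convex or concave for every $n\in\R^d$. Indeed, the latter forces $j''$ to take its values in a ray, and $j(0)=j(1)=0$. When some $n\cdot j$ has an inflection point there are planar discontinuities that dissipate $s$ and violate \eqref{kruz}, the nonclassical shocks of \cite{L}. So the theorem covers the fluxes for which the second law determines the admissible shocks. We make no claim about other fluxes. The assumption $d\ge2$ is used in \eqref{count}.
\end{remark}

Constants $C$ may depend on the model, on $R$ and on fixed test functions, but never on $N$.

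\section{Key tools and proofs of the main results}

\subsection{Reduction of the generator}

After permuting the coordinates, and reflecting the first one if necessary, we may assume that $v=(1,\alpha)$ with $\alpha\in\R^{d-1}$ and that $f$ is convex. Since $f$ is a non-zero polynomial with $f(0)=f(1)=0$, it is then strictly convex. We give the site $(z_1,z')$ the new label
\begin{equation}\label{shear}
(z_1,\,z'-\lfloor\alpha z_1\rfloor).
\end{equation}
The rates remain bounded and of finite range, though not translation invariant. Macroscopically \eqref{shear} is a linear shear, which turns \eqref{claw} into $\partial_t\rho+\partial_xf(\rho)=0$ in the variables $X=(x,Y)\in\R\times\R^{d-1}$. Unless we say otherwise, the new labels are used from now on.

A \emph{local operator} on a finite set $\Delta$ is a real matrix $M(\xi,\xi')$, indexed by $\{0,1\}^\Delta$, which has zero row sums and vanishes unless $\xi$ and $\xi'$ have the same number of particles. Its entries may have either sign. It acts on functions of $\eta$ through $\eta_\Delta$. We write $M^*1(\xi')=\sum_\xi M(\xi,\xi')$.

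\begin{lemma}[Reduction]\label{l:red}
There is an integer $K\ge1$ such that, with $I_z=\{z,z+e_1,\dots,z+Ke_1\}$ and $\Delta_z=z+[-K,K]^d$, each $L_z$ is a local operator on $\Delta_z$ and
\[
L=\sum_z(B_z+C_z),
\]
where:
\begin{enumerate}
\item[(i)] The $B_z$ are the translates of a local operator on $I_0$, and $E_\rho[B_0\sum_ww_1\eta_w]=f(\rho)$. Moreover $B_z^*1=\nabla_1Z_z$, where $Z_z$ and $Z_{z+e_1}$ depend only on $\eta_{I_z}$, and $P(\rho)=E_\rho Z$ satisfies $\chi P'=f$.
\item[(ii)] The $C_z$ are local operators on $\Delta_z$ with uniformly bounded entries, and $C_z^*1=0$.
\end{enumerate}
\end{lemma}

Thus the dynamics consists of a flow along lines, which carries the whole flux, and of local cycles. The proof is in Section \ref{s:red}.

\subsection{The local second law}

We condition the process so that its mesoscopic density becomes deterministic. Tile $\Z^d$ by \emph{cells} of side $m=\lfloor N^{2/5}\rfloor$. A \emph{history} is an event that specifies the number of particles in each cell meeting $[-N\log N,N\log N]^d$, at each multiple of $N^{3/10}$ in $[0,N\log N]$. Since $d\ge2$ we have $m^dN^{3/10}\ge cN^{11/10}$, and so
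\begin{equation}\label{count}
\log\#\{\text{histories}\}\le CN^{d-1/10}(\log N)^{d+2}=o(N^d).
\end{equation}
Let $\mathcal A_N$ be events, defined for infinitely many $N$, each contained in a single history, with $|\log\PP_N(\mathcal A_N)|=o(N^d)$. Put
\begin{equation}\label{defQ}
\QQ_N=(1-N^{-1})\,\PP_N(\,\cdot\mid\mathcal A_N)+N^{-1}\,\PP_{\pi_{1/2}} ,
\end{equation}
where $\PP_{\pi_{1/2}}$ is the stationary process. Its only purpose is to keep all finite marginals bounded away from zero. We write $\EE$ for expectation under $\QQ_N$. For finite $\Lambda$ let $p_\Lambda$ be the law of $\eta_\Lambda(t)$, and set
\[
u_z(t)=\EE\eta_z(t),\qquad H(\Lambda,t)=\sum_\xi p_\Lambda(\xi)\log p_\Lambda(\xi),\qquad \Xi(\Lambda,t)=H(\Lambda,t)-\sum_{z\in\Lambda}s(u_z(t)).
\]
Then $H\le0$, and $\Xi\ge0$ increases with $\Lambda$. Let $\partial\Lambda$ be the set of sites of $\Lambda$ with a neighbour outside.

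\begin{lemma}\label{l:ent}
For finite $\Lambda$ and $t_1<t_2$,
\begin{equation}\label{crude}
H(\Lambda,t_2)\le H(\Lambda,t_1)+C|\partial\Lambda|(t_2-t_1)+2|\log\PP_N(\mathcal A_N)|.
\end{equation}
For every $R$ we have $\int_0^{RN}\Xi([-RN,RN]^d,t)\,dt=o(N^{d+1})$.
\end{lemma}

Fix $R$, and let $\Av$ denote the average over $(t,z)\in[0,RN]\times[-2RN,2RN]^d$. For $Y\in[-R,R]^{d-1}$, a function $a_z(t)$ is viewed in the tube at $Y$ as
\[
a^Y(t,x,y)=a_z(Nt),\qquad z=\big(\lfloor Nx\rfloor,\lfloor NY+\sqrt Ny\rfloor\big).
\]
The tube variables range over $\cO=[0,R)\times U$, where $U=(-R,R)\times(-M,M)^{d-1}$ and $M$ is fixed. For a function $\Phi(x,y)$ let $[\Phi]_N(x,y)$ be the supremum of
\[
|\Phi|+|\nabla\Phi|+|\nabla_y^2\Phi|+N^{-3/4}|\partial_x^2\Phi|
\]
over the box centred at $(x,y)$ with half-sides $4K/N$ in $x$ and $4K/\sqrt N$ in $y$.

By an \emph{entropy} we mean a function $S\in C[0,1]\cap C^2(0,1)$ with $0\le S''\le C/\chi$. The function $s$ is one, as $s''=1/\chi$. Let $q_S$ be a primitive of $S'f'$, and let $S^\flat=S'\sqrt\chi$, which extends continuously to $[0,1]$. Finally put $\vartheta(u)=\arcsin\sqrt u$.

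\begin{lemma}[Local second law]\label{l:second}
There are deterministic $V_z(t)\in\R^{d-1}$, $g_z(t)\ge0$ and $\cE_z(t)\ge0$, depending on $N$ and $R$, with
\begin{equation}\label{grad}
\Av g^2\le C,\quad\Av\cE\to0,\quad|V_z|\le g_z,\quad|\vartheta(u_{z+e_i})-\vartheta(u_z)|\le N^{-1/2}g_z\quad(1\le i\le d),
\end{equation}
such that the following holds for all $Y$ and all large $N$, for test functions supported in a given compact set. If $\Phi\in C_c^2(U)$, then for almost every $t$
\begin{equation}\label{H1}
\Big|\frac d{dt}\int_Uu^Y\Phi-\int_U\Big(f(u^Y)\partial_x\Phi+\sqrt{\chi(u^Y)}\,V^Y\cdot\nabla_y\Phi\Big)\Big|\le\int_U[\Phi]_N\,\cE^Y .
\end{equation}
If $\Phi\ge0$ has compact support in $\cO$, is $C^2$ in $(x,y)$ and absolutely continuous in $t$, and $[\Phi]_N\le A$, then
\begin{equation}\label{H2}
\int_\cO\Big(s(u^Y)\partial_t\Phi+q_s(u^Y)\partial_x\Phi+s^\flat(u^Y)V^Y\cdot\nabla_y\Phi\Big)\ge-A\int_\cO\cE^Y-\int_\cO(|\partial_t\Phi|-A)_+ .
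\end{equation}
\end{lemma}

Both lemmas are proved in Section \ref{s:second}. In \eqref{H2} the function $\Phi$ need not vanish at $t=0$. We do not identify the transverse current $\sqrt{\chi(u)}\,V$. What matters is that the transverse entropy current is exactly $s'(u)$ times it.

\subsection{From one entropy to all}

The next two lemmas are deterministic. They are proved in Section \ref{s:tube}.

\begin{lemma}[Compactness]\label{l:comp}
Fix $Y$. Along any subsequence for which $g^Y$ is bounded in $L^2(\cO)$ and $\cE^Y\to0$ in $L^1(\cO)$, the functions $u^Y$ are precompact in $L^2(\cO)$.
\end{lemma}

Let $u:\cO\to[0,1]$ and $u_0:(-R,R)\to[0,1]$ be measurable, and let $V$ and $\nabla_y\vartheta(u)$ belong to $L^2(\cO)$. For an entropy $S$ and $\Phi\in C_c^\infty(\cO)$ define
\[
\mathcal D_S(\Phi)=\int_\cO\Big(S(u)\partial_t\Phi+q_S(u)\partial_x\Phi+S^\flat(u)V\cdot\nabla_y\Phi\Big)+\int_US(u_0)\Phi(0).
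\]
We call $(u,V)$ a \emph{tube solution} with initial value $u_0$ if $\mathcal D_S=0$ for affine $S$. For a bounded function $\beta(x)$, we say that $S$ is \emph{dissipated with excess $\beta$} if $\mathcal D_S(\Phi)+\int_U\beta\,\Phi(0)\ge0$ for all $\Phi\ge0$. A \emph{multiplier} is a smooth monotone function $a:[0,1]\to[0,\infty)$ which is constant near $0$ and near $1$.

\begin{lemma}[Change of entropy]\label{l:mult}
Suppose that a tube solution dissipates $S$ with excess $\beta$. If $a$ is a multiplier and $\tilde S''=aS''$, then it dissipates $\tilde S$ with excess $a(u_0)\beta$.
\end{lemma}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
In Steps 1--3 we consider an arbitrary sequence of the form \eqref{defQ}. Put $U_N(t,X)=u_{\lfloor NX\rfloor}(Nt)$.

\emph{Step 1. Averaging over tubes.} Let $\nu_{t,X}$ be the Young measure of a subsequence of $U_N$. Let $a_1,a_2$ be multipliers, $a=a_1a_2$ and $S''=a/\chi$. We claim that for non-negative $\psi\in C_c^\infty([0,\infty)\times\R^d)$,
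\begin{equation}\label{mv}
\iint\big(\la\nu,S\ra\partial_t\psi+\la\nu,q_S\ra\partial_x\psi\big)+\int\big(S(\rho_0)+a(\rho_0)\log2\big)\psi(0)\ge0 .
\end{equation}
Choose $R$ so that $\psi$ is supported in $[0,R)\times(-R,R)^d$. Fix $M$ and a smooth probability density $\theta_M$ with compact support in $(-M,M)^{d-1}$ and $|\nabla\theta_M|\le CM^{-d}$. With $\Phi^Y(t,x,y)=\psi(t,x,Y)\theta_M(y)$, set
\begin{align*}
\mathcal I_N(Y)&=\int_\cO\big(S(u^Y)\partial_t\Phi^Y+q_S(u^Y)\partial_x\Phi^Y\big)+\int_U\big(S+a\log2\big)(\rho_0(x,Y))\,\Phi^Y(0),\\
\mathcal G_N(Y)&=M^{1-d}\int_\cO(g^Y)^2 .
\end{align*}
Since $u^Y(t,x,y)=U_N(t,x,Y+y/\sqrt N)$, the integral $\int\mathcal I_N\,dY$ over $[-R,R]^{d-1}$ converges to the left side of \eqref{mv}. Also $\limsup\int\mathcal G_N\,dY\le C$, with $C$ independent of $M$.

A smooth function of $(x,y)$ varies by $O(m_N/\sqrt N)$ on each of the tiles in \eqref{init}. So \eqref{init} and the continuity of translations in $L^1$ give, for $\Phi\in C_c^\infty(U)$,
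\[
\int\Big|\int_U\Phi\,\big(u^Y(0)-\rho_0(\cdot,Y)\big)\Big|\,dY\to0 .
\]
Passing to a subsequence, we may assume that for almost every $Y$ we have $u^Y(0)\rightharpoonup\rho_0(\cdot,Y)$ and $\cE^Y\to0$ in $L^1(\cO)$.

Fix such a $Y$, and a further subsequence along which $\mathcal G_N(Y)$ has a finite limit $\mathcal G$. By Lemma \ref{l:comp} we may assume that $u^Y\to u$ strongly and $V^Y\rightharpoonup V$ weakly in $L^2(\cO)$. By \eqref{grad}, $\nabla_y\vartheta(u)\in L^2$. By \eqref{H1}, $(u,V)$ is a tube solution with initial value $\rho_0(\cdot,Y)$. By \eqref{H2}, and because $s\ge-\log2$, it dissipates $s$ with excess $\log2$. Two applications of Lemma \ref{l:mult} show that it dissipates $S$ with excess $a(\rho_0)\log2$. Hence
\[
\lim\mathcal I_N(Y)\ge-CM^{-d}\int_\cO|V|\ge-CM^{-1}(1+\mathcal G).
\]
As $\mathcal I_N$ is bounded, it follows that $\liminf_N\{\mathcal I_N(Y)+CM^{-1}(1+\mathcal G_N(Y))\}\ge0$ for almost every $Y$. By Fatou's lemma the left side of \eqref{mv} is at least $-C/M$. Letting $M\to\infty$ proves the claim.

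\emph{Step 2. Identification of the limit.} Fix $k\in(0,1)$. Take $a$ non-increasing, positive on $[0,k)$ and zero on $[k,1]$, and take $S=0$ on $[k,1]$. Then $S>0$ on $[0,k)$. Testing \eqref{mv} with $(1-t/\tau)_+\psi(X)$ gives
\[
\limsup_{\tau\to0}\frac1\tau\int_0^\tau\!\!\int\la\nu,S\ra\psi\le C\int_{\{\rho_0<k\}}\psi .
\]
By density this holds for all $\psi\ge0$ in $L^1$, in particular for those supported in $\{\rho_0\ge k\}$. On that set, therefore, the average of $\la\nu,(k-\cdot)_+\ra$ over $t\in[0,\tau]$ tends to zero in $L^1_{loc}$. A non-decreasing multiplier gives the same for $(\cdot-k)_+$ on $\{\rho_0\le k\}$. Letting $k$ run through a fine grid, we find
\begin{equation}\label{trace}
\frac1\tau\int_0^\tau\la\nu_{t,X},|\cdot-\rho_0(X)|\ra\,dt\to0\qquad\text{in }L^1_{loc}.
\end{equation}

Next choose $a_1$ non-decreasing and $a_2$ non-increasing, so that $a$ is supported in a small neighbourhood of $k$ and $\int a/\chi=2$. Normalize the affine part of $S$ and the constant in $q_S$ suitably. As the neighbourhood shrinks, $S(u)\to|u-k|$ and $q_S(u)\to\operatorname{sgn}(u-k)(f(u)-f(k))$ uniformly. So \eqref{mv} yields
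\begin{equation}\label{mvK}
\iint\Big(\la\nu,|\cdot-k|\ra\partial_t\psi+\la\nu,\operatorname{sgn}(\cdot-k)(f-f(k))\ra\partial_x\psi\Big)+\int|\rho_0-k|\,\psi(0)\ge0
\end{equation}
for $\psi\ge0$ vanishing near $t=0$, and then, by \eqref{trace} and a cutoff in time, for all $\psi\ge0$. The cases $k\notin(0,1)$ follow by letting $k\to0,1$.

We now use DiPerna's uniqueness theorem \cite{D}, in the form given in \cite{EGH} for data in $L^\infty$. It states that a Young measure with bounded support which satisfies \eqref{mvK} for all $k\in\R$ and all test functions $\psi\ge0$ is the Dirac mass at the entropy solution. Thus $U_N\to\rho$ in $L^1_{loc}([0,\infty)\times\R^d)$.

\emph{Step 3. Fixed times.} Return to the original labels, and let $\Lambda=[-RN,RN]^d$. Lemma \ref{l:ent} applies to this set, since $\Xi$ is monotone. Use \eqref{crude} with $t_2=Nt$ and average over $t_1\in[N(t-\tau),Nt]$. Letting $N\to\infty$ and then $\tau\to0$, we obtain from Step 2 and the continuity of $\rho$ in time that
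\begin{equation}\label{Hupper}
\limsup N^{-d}H(\Lambda,Nt)\le\int_{[-R,R]^d}s(\rho(t)).
\end{equation}
By \eqref{cost}--\eqref{young} below, for smooth compactly supported $\psi$ and bounded $t,t'$ we have $|\int(U_N(t)-U_N(t'))\psi|\le C|t-t'|+o(1)$. Hence $U_N(t)\rightharpoonup\rho(t)$, and $\xi_N=\eta(Nt)^{(\ell_N)}(N\,\cdot)$ satisfies $\EE\xi_N\rightharpoonup\rho(t)$.

The Shannon entropy of a tile of side $\ell$ is at most $\log(\ell^d+1)-\ell^d\,\EE s(\eta^{(\ell)})$. By subadditivity and \eqref{Hupper}, $\limsup\EE\int s(\xi_N)\le\int s(\rho(t))$, with integrals over $[-R,R]^d$. The function $s(u)-2u^2$ is convex, so Jensen's inequality and weak lower semicontinuity give $\limsup\EE\int\xi_N^2\le\int\rho(t)^2$. Therefore
\begin{equation}\label{L2}
\EE\int_{[-R,R]^d}|\xi_N-\rho(t)|^2\to0 .
\end{equation}

\emph{Step 4. Removing the conditioning.} If (a) fails, the event in (a) has probability $e^{-o(N^d)}$ along a subsequence. By \eqref{count}, so does its intersection $\mathcal A_N$ with some history. Since $\QQ_N(\mathcal A_N)\to1$, this contradicts \eqref{L2}.

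For (b), call a history likely if its probability is at least $(N\,\#\{\text{histories}\})^{-1}$. The other histories have total probability at most $1/N$. The bound \eqref{Hupper} holds for every sequence of likely histories, hence uniformly over them, and the second term of \eqref{defQ} affects $H$ only by $o(N^d)$. Since $\sum p\log p$ is convex and non-positive, \eqref{Hupper} also holds for $\PP_N$ itself. The opposite bound follows from subadditivity and the convexity of $s$, because the mean density converges weakly to $\rho(t)$ by (a).
\end{proof}

\section{Proof of the reduction lemma}\label{s:red}

In this section we use the original labels. We begin with two observations.

First, let $W$ be a function of $\eta_\Delta$ with $E_\rho W=0$ for all $\rho$. Then $W$ sums to zero on each set $\Sigma$ of configurations on $\Delta$ with a given number of particles. Putting $M(\xi,\xi')=W(\xi')/|\Sigma|$ for $\xi,\xi'\in\Sigma$ defines a local operator on $\Delta$ with $M^*1=W$.

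Second, every local operator satisfies $E_\rho[MF]=E_\rho[F\,M^*1]$, because it conserves particles. Take $F=\sum_ww_i(\eta_w-\rho)$, summed over a large box. If $M^*1=\sum_k\nabla_kW^k_0$, summation by parts gives
\begin{equation}\label{fluxid}
E_\rho\Big[M\sum_ww_i\eta_w\Big]=\sum_w\operatorname{Cov}_\rho(\eta_w,W^i)=\chi(\rho)\frac d{d\rho}E_\rho W^i .
\end{equation}
The left side of \eqref{div} is $L_0^*1$, so $j_i=\chi\,\frac d{d\rho}E_\rho W^i$. After subtracting constants from the $W^i$ we have $E_\rho W^i=v_iP(\rho)$, where $P(\rho)=\int_0^\rho f/\chi=\sum_{k\ge1}P_k\rho^k$ is a polynomial. Let
\[
Z=\sum_kP_k\,\eta_0\eta_{e_1}\cdots\eta_{(k-1)e_1}.
\]

For $n\in\Z$ let $\delta_n=(0,\lfloor\alpha(n+1)\rfloor-\lfloor\alpha n\rfloor)$, and put $z^+=z+e_1+\delta_{z_1}$. In the new labels $z\mapsto z^+$ is the shift by $e_1$. Define $\tilde Z_z$ like $Z_z$, but using the sites $z,z^+,z^{++},\dots$, so that $\tilde Z_z$ becomes a translate of $Z$ in the new labels. The first observation gives operators $B_z$ with $B_z^*1=\tilde Z_{z^+}-\tilde Z_z$. They satisfy (i), by \eqref{fluxid}.

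Consider now families of functions, or of operators, whose member with index $z$ is supported within a bounded distance of $z$ and is bounded uniformly in $z$. Write $W_z\approx W'_z$ if $W_z-W_z'=M_z^*1$ for such a family of local operators with $\sum_zM_z=0$. It suffices to prove that $L_z^*1\approx B_z^*1$, for then $C_z=L_z-B_z-M_z$ satisfies (ii).

Suppose that $E_\rho W_z=0$ for all $\rho$ and $z$, and that $\sigma$ is a bijection of $\Z^d$ with bounded displacement. Then
\begin{equation}\label{move}
W_{\sigma z}\approx W_z ,
\end{equation}
as one sees by writing $W_z=M_z^*1$ and using the family $M_{\sigma z}-M_z$. Applying \eqref{move} to $W^i_z-v_iZ_z$ and to $\tilde Z_z-Z_z$, we get
\[
L_z^*1\approx\sum_iv_i\nabla_iZ_z,\qquad B_z^*1\approx Z_{z^+}-Z_z .
\]
Telescope $Z_{z^+}-Z_z$ along a lattice path whose shape depends only on $n=z_1$, and whose last step is $e_1$. Each term is $\pm\nabla_iZ$ at a site differing from $z$ by a transverse vector that depends only on $n$. By \eqref{move} it may be moved to $z$. So $B_z^*1\approx\nabla_1Z_z+\sum_{i\ge2}\delta_{n,i}\nabla_iZ_z$. With the bounded vectors $\theta_n=(0,\alpha n-\lfloor\alpha n\rfloor)$ this gives
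\begin{align*}
L_z^*1-B_z^*1&\approx\sum_{i\ge2}(\theta_{n+1,i}-\theta_{n,i})\nabla_iZ_z\approx\sum_{i\ge2}\theta_{n+1,i}\big(\nabla_iZ_z-\nabla_iZ_{z+e_1}\big)\\
&=-\sum_{i\ge2}\nabla_i\big(\theta_{n+1,i}\nabla_1Z_z\big)\approx0 .
\end{align*}
The last two relations $\approx$ are \eqref{move} for the shifts by $e_1$ and by $e_i$. Taking $K$ large enough completes the proof of Lemma \ref{l:red}. \qed

\section{Proof of the local second law}\label{s:second}

\subsection{Entropy production}

Let $b$ run over the possible jumps, that is, over ordered pairs of sites. Write $c_b(\eta)$ for the rate of $b$, including the exclusion factor, and $\eta^b$ for the exchanged configuration. By Girsanov's theorem for point processes \cite[Ch.~III]{JS}, under $\PP_N(\cdot\mid\mathcal A_N)$ the jumps have predictable intensities $\tilde c_b(t)$. On the stationary component of $\QQ_N$ put $\tilde c_b=c_b$. With $\kappa_b=\tilde c_b\log(\tilde c_b/c_b)-\tilde c_b+c_b\ge0$, the entropy inequality applied to the exponential martingales of the jumps gives
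\begin{equation}\label{cost}
\EE\sum_b\int_0^\infty\kappa_b\,dt\le|\log\PP_N(\mathcal A_N)|=o(N^d).
\end{equation}
For local functions $W$ and almost every $t$,
\begin{equation}\label{forward}
\frac d{dt}\EE W(\eta(t))=\sum_b\EE\big[\tilde c_b\,(W(\eta^b)-W(\eta))\big].
\end{equation}
We shall use Young's inequality and a consequence of it,
\begin{equation}\label{young}
\tilde c_b\,a\le\kappa_b+c_b(e^a-1)\quad(a\in\R),\qquad|\tilde c_b-c_b|\le C(\kappa_b+\sqrt{\kappa_b}).
\end{equation}

Given a finite set $\Lambda$, put $F(\eta,\eta')=\log\big(p_\Lambda(\eta')/p_\Lambda(\eta)\big)$ and $F_b=F(\eta,\eta^b)$. By \eqref{forward},
\begin{equation}\label{dH}
\frac d{dt}H(\Lambda,t)=\sum_b\EE[\tilde c_bF_b].
\end{equation}
Given $\eta_\Lambda$ there are at most four possibilities for $\eta^b_\Lambda$. So $\EE e^{F_b}\le4$, and each term of \eqref{dH} is at most $\EE\kappa_b+C$. Call $b$ interior if it starts at a site $z$ with $\Delta_z\subset\Lambda$. For interior $b$, \eqref{young} with $a=F_b/2$ gives
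\[
\EE[\tilde c_bF_b]\le2\EE\kappa_b+\sum_\xi c_b(\xi)\big(p_\Lambda(\xi^b)-p_\Lambda(\xi)\big)-\sum_\xi c_b(\xi)\Big(\sqrt{p_\Lambda(\xi^b)}-\sqrt{p_\Lambda(\xi)}\Big)^2 .
\]
The middle terms add up to $\sum_{\Delta_z\subset\Lambda}\EE[L_z^*1]$, which telescopes to $O(|\partial\Lambda|)$ by \eqref{div}. Hence
\begin{equation}\label{prod}
\frac d{dt}H(\Lambda,t)+\sum_{b\text{ interior}}\sum_\xi c_b(\xi)\Big(\sqrt{p_\Lambda(\xi^b)}-\sqrt{p_\Lambda(\xi)}\Big)^2\le C|\partial\Lambda|+2\sum_b\EE\kappa_b .
\end{equation}
This proves \eqref{crude}.

From now on let $\Lambda_*=[-4RN,4RN]^d$ and $p=p_{\Lambda_*}$, and define
\[
D_z=\sum_{w,w'\in\Delta_z}\sum_\eta\Big(\sqrt{p(\eta^{w,w'})}-\sqrt{p(\eta)}\Big)^2\le C,\qquad\bar\kappa_z=\sum_{b\subset\Delta_z}\EE\kappa_b .
\]
By coercivity, an exchange within $\Delta_z$ is a product of boundedly many nearby exchanges for which the two opposite rates have a positive sum. Integrate \eqref{prod} for $\Lambda_*$, using $|H(\Lambda_*,t)|\le CN^d$ and \eqref{cost}. The result is
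\begin{equation}\label{Dbound}
\Av D\le C/N,\qquad\Av\bar\kappa=o(1/N).
\end{equation}
The same bounds hold with $[-3RN,3RN]^d$ in the definition of $\Av$.

Hellinger distance decreases on passing to marginals. So for $w\in\Delta_z$,
\begin{equation}\label{hell}
(\sqrt{u_w}-\sqrt{u_z})^2+(\sqrt{1-u_w}-\sqrt{1-u_z})^2\le D_z .
\end{equation}
It follows that $|\vartheta(u_w)-\vartheta(u_z)|\le C\sqrt{D_z}$, and that $\eta$ is non-constant on $\Delta_z$ with probability at most $C(\chi(u_z)+D_z)$.

A \emph{sector} at $z$ is a set of configurations with given values outside $\Delta_z$ and a given number of particles in $\Delta_z$. Let $W$ be a function of $\eta_{\Delta_z}$ that sums to zero on each sector. It vanishes when $\eta$ is constant on $\Delta_z$, and in computing $\EE W$ we may subtract from $p$ its minimum on each sector. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{sector}
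|\EE W|\le C\|W\|_\infty\sqrt{D_z}\,\sqrt{\chi(u_z)+D_z}.
\end{equation}

\subsection{Conditional local equilibrium}

Say that $\Lambda\subset\Lambda_*$ is \emph{$\ell$-open at $z$} if its complement contains a segment of $\ell$ consecutive sites, parallel to $e_1$, with an endpoint in $\Delta_z$. Define
\[
\varepsilon^\ell_z(t)=\max_{\Lambda\ \ell\text{-open at }z}\ \EE\,\big\|\QQ_N\big(\eta_{\Delta_z}(t)\in\cdot\mid\eta_{\Lambda\setminus\Delta_z}(t)\big)-\pi_{u_z(t)}\big\|_1 .
\]
This quantity decreases with $\ell$. We write \emph{open} and $\varepsilon_z$ when $\ell=\lfloor N^{1/10}\rfloor$.

\begin{lemma}\label{l:le}
$\Av\varepsilon\to0$.
\end{lemma}

\begin{proof}
Let $\bar\eta_z$ be the density in the cell containing $z$. At the times recorded by the history it is deterministic off an event of probability $1/N$. Between those times it changes by $m^{-d}$ at each jump across the boundary of the cell, and $\tilde c_b\le C(1+\kappa_b)$. Hence $\Av\operatorname{Var}\bar\eta\le CN^{3/10}/m\to0$.

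An exchange of two sites at distance $O(m)$ is a product of $O(m)$ nearest neighbour exchanges along a path. So it changes $p$, in $\ell^1$, by at most $C\sum\sqrt{D_w}$, the sum being along the path. For a fixed displacement, the average of this bound is at most $Cm/\sqrt N$, which tends to zero. In particular $\Av|\EE\bar\eta_z-u_z|\to0$. Now fix $h\ne h'$ in $\Z^d$. Exchange $z+h$, and then $z+h'$, with uniformly chosen sites of the cell of $z$. Coincidences among these sites have probability $O(m^{-d})$, so
\begin{equation}\label{two}
\Av\big|\EE(\eta_{z+h}-u_z)(\eta_{z+h'}-u_z)\big|\le\Av\EE(\bar\eta_z-u_z)^2+o(1)\to0 .
\end{equation}

Fix $\ell$ and let $\Lambda$ be $\ell$-open at $z$. Let $\Gamma$ be the union of $\Delta_z$ and the segment, and $\bar\eta_\Gamma$ the density in $\Gamma$. Note that $\Lambda\setminus\Delta_z$ does not meet $\Gamma$. Replacing $p$ by its average over the permutations of $\Gamma$ changes the expectation in the definition of $\varepsilon^\ell_z$ by at most $C_\ell\sum_{w\in\Gamma}\sqrt{D_w}$. After the replacement, given $\bar\eta_\Gamma$ and the configuration outside $\Gamma$, the variables in $\Delta_z$ are a sample without replacement. Their law is within $C/\ell+C|\bar\eta_\Gamma-u_z|$ of $\pi_{u_z}$. The replacement does not change the law of $\bar\eta_\Gamma$, and \eqref{two} gives $\limsup\Av\EE(\bar\eta_\Gamma-u_z)^2\le1/\ell$ for each of the at most $2|\Delta_0|$ shapes of $\Gamma$. Thus $\limsup\Av\varepsilon^\ell\le C\ell^{-1/2}$, and the lemma follows by monotonicity in $\ell$.
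\end{proof}

Order a finite set $\Lambda\subset[-2RN,2RN]^d$ lexicographically. The set of predecessors of $z$ is open at $z$. So the conditional mean of $\eta_z$ given its predecessors is within $2\varepsilon_z$ of $u_z$ in $L^1$. The chain rule for entropy and the bound $|s(a)-s(b)|\le C|a-b|^{1/2}$ yield
\begin{equation}\label{Xi}
\Xi(\Lambda,t)\le C\sum_{z\in\Lambda}\sqrt{\varepsilon_z(t)} .
\end{equation}
This completes the proof of Lemma \ref{l:ent}.

\subsection{The entropy flux through a boundary}

Let $\delta=\delta_N\to0$, with $\delta\ge1/N$. Call $(t,z)$ \emph{quiet} if $D_z\le\delta$ and $\varepsilon_z\le\delta^{|\Delta_0|+2}$, and \emph{good} if in addition $\delta\le u_z\le1-\delta$. Put
\[
\lambda_z=s'(u_z)\ind_{\rm good},\qquad\omega_z=\delta^{1/5}+\ind_{\text{not quiet}} .
\]
By \eqref{Dbound} and Lemma \ref{l:le}, we can let $\delta\to0$ so slowly that $\Av\omega^2\to0$. Let $\omega_z(\Lambda)$ equal $\omega_z$ if $\Lambda$ is open at $z$, and $\log N$ otherwise. Write $n_\Lambda=\sum_{z\in\Lambda}\eta_z$, and say that $\Lambda$ \emph{cuts} a set if that set meets both $\Lambda$ and its complement.

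\begin{lemma}\label{l:flux}
For $\Lambda\subset[-\frac32RN,\frac32RN]^d$ and almost every $t\le RN$,
\begin{align*}
\frac d{dt}H(\Lambda,t)\le{}&\sum_{I_z\subset\Lambda}\EE[\nabla_1Z_z]+\sum_z\lambda_z\EE[(B_z+C_z)n_\Lambda]+C\sum_{z\in\Lambda}\bar\kappa_z\\
&+C\sum_{\Lambda\text{ cuts }I_z}\omega_z(\Lambda)+C\sum_{\Lambda\text{ cuts }\Delta_z}\Big(\sqrt{\bar\kappa_z}+D_z^{3/4}+\sqrt{D_z}\,\omega_z(\Lambda)\Big).
\end{align*}
\end{lemma}

The terms of the last sum are $o(N^{-1/2})$ on average where $\Lambda$ is open. This is the precision needed on the lateral boundary of a tube.

\begin{proof}
A \emph{move at $z$} is a pair $(\eta,\eta')$ of distinct configurations in the same sector at $z$. It is \emph{regular} if $p(\eta')\ge p(\eta)/2$, and \emph{inner} if $\eta=\eta'$ outside $\Lambda$. For a function $\Psi$ of moves and a local operator $M$, write
\[
\la\Psi\ra_z=\sum_{\text{moves at }z}p(\eta)\Psi(\eta,\eta'),\qquad[M,\Psi]=\sum_{\eta\ne\eta'}p(\eta)M(\eta,\eta')\Psi(\eta,\eta').
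\]
Since $B_z$ and $C_z$ have entries of both signs, we truncate $F$ before decomposing $L$. Let $G=F$ on regular moves and $G=F_+$ on the others. Let $\hat G=e^F-1$ on inner moves and $\hat G=G$ on the others.

\emph{Bounds on the truncation.} We claim that
\begin{equation}\label{Gfacts}
\la e^{|G|}\ra_z\le C,\qquad\la\ind_{\rm irregular}\ra_z\le CD_z,\qquad\la|\hat G-G|\ra_z\le CD_z^{3/4}.
\end{equation}
As before, $\la e^F\ra_z\le C$. On regular moves $p(\eta)e^{-F(\eta,\eta')}\le2p(\eta')e^{F(\eta',\eta)}$. Together these give the first bound. The second holds because $p(\eta)\le C(\sqrt{p(\eta)}-\sqrt{p(\eta')})^2$ on irregular moves. An inner move is a permutation of $\Delta_z\cap\Lambda$, so contraction of the Hellinger distance gives $\la\ind_{\rm inner}(e^{F/2}-1)^2\ra_z\le CD_z$. In particular the inner moves with $F<-1$ have mass at most $CD_z$. On inner moves
\[
|\hat G-G|\le C(e^{F/2}-1)^2+(1+|G|)\,\ind\{F<-1\text{ or irregular}\},
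\]
and the third bound follows from H\"older's inequality.

Next let $\Psi_z=G-\lambda_z\big(n_\Lambda(\eta')-n_\Lambda(\eta)\big)$. We claim that
\begin{equation}\label{Psi}
\la\Psi_z^2\ra_z^{1/2}\le C\omega_z(\Lambda).
\end{equation}
By \eqref{Gfacts}, $\la\Psi_z^4\ra_z^{1/4}\le C(1+|\lambda_z|)$. This suffices unless $\Lambda$ is open at $z$ and $z$ is quiet. If $z$ is quiet but not good, then $\lambda_z=0$ and the moves at $z$ have total mass at most $C\delta$, which again suffices. Suppose that $z$ is good and $\Lambda$ is open at $z$. Off an event of probability $\delta$, the conditional law of $\eta_{\Delta_z}$ given $\eta_{\Lambda\setminus\Delta_z}$ is within $\delta^{|\Delta_0|+1}$ of $\pi_{u_z}$, whose atoms are at least $\delta^{|\Delta_0|}$. There $|\Psi_z|\le C\delta$ on regular moves. So the left side of \eqref{Psi} is at most $C\delta^{1/4}|\log\delta|\le C\delta^{1/5}$.

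\emph{Removing the tilt.} For $b\subset\Lambda$, \eqref{young} gives $\tilde c_bF_b\le\kappa_b+c_b\hat G$. If $\Lambda$ cuts $b$, then for $0<\theta\le1$ it gives
\[
\tilde c_bF_b\le\tilde c_bG\le c_b\hat G+\kappa_b/\theta+C\theta e^{|G|}.
\]
Take expectations, optimize over $\theta$, and use \eqref{dH}:
\[
\frac d{dt}H(\Lambda,t)\le[L,\hat G]+C\sum_{z\in\Lambda}\bar\kappa_z+C\sum_{\Lambda\text{ cuts }\Delta_z}\sqrt{\bar\kappa_z}.
\]

\emph{Decomposing the generator.} By Lemma \ref{l:red}, $[L,\hat G]$ is the sum of the terms $[M,\hat G]$, where $M$ is either $B_z$, with support $I_z$, or $C_z$, with support $\Delta_z$. If the support misses $\Lambda$, the term vanishes. If the support lies in $\Lambda$, then
\[
[M,\hat G]=\sum_{\xi,\xi'}M(\xi,\xi')\big(p_\Lambda(\xi')-p_\Lambda(\xi)\big)=\EE[M^*1],
\]
which is $\EE[\nabla_1Z_z]$ for $B_z$ and zero for $C_z$. In both situations $Mn_\Lambda=0$. If $\Lambda$ cuts the support, then
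\[
[M,\hat G]=\lambda_z\EE[Mn_\Lambda]+[M,\Psi_z]+O(D_z^{3/4}).
\]
By \eqref{Psi}, $|[B_z,\Psi_z]|\le C\omega_z(\Lambda)$. It remains to show that $|[C_z,\Psi_z]|\le C\sqrt{D_z}\la\Psi_z^2\ra_z^{1/2}$.

The sectors on which $\max p>2\min p$ have total mass at most $CD_z$, so their contribution obeys this bound by the Cauchy--Schwarz inequality. On any other sector all moves are regular, so $\Psi_z(\eta,\eta')=\psi(\eta')-\psi(\eta)$ for some function $\psi$. The row and column sums of $C_z$ vanish, so $\sum C_z(\eta,\eta')\Psi_z(\eta,\eta')=0$ over the sector. We may therefore replace the weight $p(\eta)$ by
\[
p(\eta)-\min p\le2\sqrt{p(\eta)}\,\big(\sqrt{p(\eta)}-\sqrt{\min p}\,\big),
\]
and the Cauchy--Schwarz inequality gives the bound again.
\end{proof}

\subsection{Proof of Lemma \ref{l:second}}

Write sites as $w=(w_1,w')$, and define the mean currents
\[
J^\parallel_z=\EE\Big[B_z\sum_ww_1\eta_w\Big]=f(u_z)+O(\varepsilon_z),\qquad J^\perp_z=\EE\Big[C_z\sum_ww'\eta_w\Big].
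\]
Let $V_z=\sqrt{N/\chi(u_z)}\,J^\perp_z$ at good points and $V_z=0$ elsewhere. With a large constant $C$, put $g_z=C\sqrt{ND_z}$ and
\[
\cE_z=C\Big(N\bar\kappa_z+\sqrt{N\bar\kappa_z}+\sqrt N\,D_z^{3/4}+(1+g_z)\,\omega_z+N^{-1/20}\log N\Big).
\]
Since $C_z^*1=0$, any function of the form $C_zW$ sums to zero on each sector. So \eqref{sector} gives
\begin{equation}\label{Jperp}
|V_z|\le g_z,\qquad\big|\sqrt NJ_z^\perp-\sqrt{\chi(u_z)}\,V_z\big|\le g_z\omega_z .
\end{equation}
The rest of \eqref{grad} follows from \eqref{Dbound}, \eqref{hell} and $\Av\omega^2\to0$.

Given $\Phi$, let $\varphi(z)$, for $z\in\R^d$, be the average of $\Phi(w_1/N,(w'-NY)/\sqrt N)$ over $w\in z+[0,1)^d$. Then $N^{-(d+1)/2}\sum_z\varphi(z)a_z=\int\Phi\,a^Y$ for any $a$. In the same way $N\partial_1\varphi$ corresponds to $\partial_x\Phi$, and $\sqrt N\nabla'\varphi$ to $\nabla_y\Phi$. Let $A_z$ be the infimum of $[\Phi]_N$ over the set of $(x,y)$ corresponding to the site $z$. As time is speeded up by $N$, we can afford errors of size $A_z\cE_z/N$ per site and unit of microscopic time in \eqref{H1}, and $A\cE_z/N$ in \eqref{H2}.

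Put $n_\varphi=\sum\varphi(z)\eta_z$. By Taylor's formula, conservation of particles and \eqref{sector},
\begin{equation}\label{taylor}
\begin{aligned}
\EE[B_zn_\varphi]&=\partial_1\varphi(z)J^\parallel_z+O(A_zN^{-5/4}),\\
\EE[C_zn_\varphi]&=\nabla'\varphi(z)\cdot J^\perp_z+O\big(A_zN^{-1}\sqrt{D_z}\big).
\end{aligned}
\end{equation}
By \eqref{forward} and \eqref{young}, $\frac d{dt}\EE n_\varphi$ differs from $\EE[Ln_\varphi]$ by at most $CN^{-1/2}\sum A_z(\bar\kappa_z+\sqrt{\bar\kappa_z})$. With \eqref{Jperp} this proves \eqref{H1}.

To prove \eqref{H2}, let $\varphi\ge0$, at first independent of time, and consider
\[
H_\varphi(t)=\int_0^\infty H(\Lambda_a,t)\,da,\qquad\Lambda_a=\{z\in\Z^d:\varphi(z)>a\}.
\]
We integrate Lemma \ref{l:flux} over $a$. The set of levels for which $z\in\Lambda_a$ has measure at most $A$. The levels for which $\Lambda_a$ cuts $I_z$ have measure at most $CA/N$, and those for which it cuts $\Delta_z$ have measure at most $CA/\sqrt N$.

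Most of the latter are open at $z$. Let $w$ minimize $\varphi$ on $\Delta_z$, so that $\Lambda_a$ cuts $\Delta_z$ only if $a\ge\varphi(w)$. Since $|\partial_1^2\varphi|\le AN^{-5/4}$, for one of the two signs we have
\[
\varphi(w\pm ie_1)\le\varphi(w)+AN^{-21/20},\qquad0\le i\le N^{1/10}.
\]
So the levels for which $\Lambda_a$ cuts $\Delta_z$ without being open at $z$ have measure at most $AN^{-21/20}$. All the error terms of Lemma \ref{l:flux} are therefore affordable, and up to such errors
\[
\frac d{dt}H_\varphi\le\sum_z\Big(\min_{I_z}\varphi\Big)\EE[\nabla_1Z_z]+\sum_z\lambda_z\EE[(B_z+C_z)n_\varphi].
\]
By \eqref{sector}, $|\EE\nabla_1Z_z|\le C\sqrt{D_z}\le C\omega_z$, so we may replace the minimum by $\varphi(z)$. Summing by parts and using $\EE Z_z=P(u_z)+O(\varepsilon_z)$ turns the first sum into $-\sum\partial_1\varphi(z)P(u_z)$. In the second sum we use \eqref{taylor}, together with
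\[
\lambda_zJ^\parallel_z=(s'f)(u_z)+O(\omega_z),\qquad\sqrt N\lambda_zJ^\perp_z=s^\flat(u_z)V_z,\qquad|\lambda_z|\sqrt{D_z}\le C\omega_z .
\]
The first of these uses $|s'f|\le C\chi|\log\chi|$ at points that are not good. Since $P'=s''f$, we may take $q_s=s'f-P$. Thus, up to affordable errors,
\begin{equation}\label{frozen}
\frac d{dt}H_\varphi\le\sum_z\Big(q_s(u_z)\,\partial_1\varphi(z)+N^{-1/2}s^\flat(u_z)V_z\cdot\nabla'\varphi(z)\Big).
\end{equation}

Now let $\varphi$ depend on time. Let $\Lambda^\circ$ be the set of sites at which it is ever non-zero. If $z_1,z_2,\dots$ lists $\Lambda^\circ$ in decreasing order of $\varphi$, then
\[
H_\varphi=\sum_i\varphi(z_i)\big(s(u_{z_i})+\iota_i\big),
\]
where $\iota_i\in[0,\log2]$ is the mutual information between $\eta_{z_i}$ and its predecessors. For every ordering, $\sum\iota_i=\Xi(\Lambda^\circ,t)$. So $H_\varphi$ is a continuous piecewise linear function of $\varphi$, and the time dependence of $\varphi$ adds to \eqref{frozen} at most
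\[
\sum_zs(u_z)\dot\varphi(z)+\frac AN\,\Xi(\Lambda^\circ,t)+\sum_z\Big(|\dot\varphi(z)|-\frac AN\Big)_+ .
\]
The middle term is affordable by \eqref{Xi}. By Jensen's inequality, the last one is accounted for by the last term of \eqref{H2}. Finally, $H_\varphi\le0$ at time zero and $H_\varphi=0$ at time $RN$, so the integral of its derivative is non-negative. This proves \eqref{H2}. \qed

\section{Proofs of the compactness and change of entropy lemmas}\label{s:tube}

Both proofs rest on the sign of Tartar's determinant
\begin{align*}
T_S(u,k)&=(u-k)\big(q_S(u)-q_S(k)\big)-\big(f(u)-f(k)\big)\big(S(u)-S(k)\big)\\
&=\frac12\int_k^u\!\!\int_k^u\big(S'(a)-S'(b)\big)\big(f'(a)-f'(b)\big)\,da\,db\ \ge0 .
\end{align*}
For $S=s$ it is continuous on $[0,1]^2$ and positive off the diagonal.

\begin{proof}[Proof of Lemma \ref{l:comp}]
We drop the superscript $Y$. Fix $0\le\psi\in C_c^\infty(\cO)$ and small $0<r<\gamma$. Let
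\[
k_r(x)=\tfrac12\operatorname{sgn}(x)(1-|x|/r)_+ .
\]
Then $\|k_r\|_1=r/2$ and $k_r'=\delta_0-\beta_r$, where $\beta_r$ is the uniform density on $[-r,r]$. Let $\theta_N(x,y)$ be a standard mollifier of width $N^{-3/4}$ in $x$ and $\gamma$ in $y$, and let $\cK_N$ be its convolution with $k_r$ in the variable $x$. We use the test function
\[
\Phi_N=\psi\,(r-\cK_N*u)\ge0 .
\]
For fixed $r$ and $\gamma$, both $\sup[\Phi_N]_N$ and $\int[\cK_N]_N$ are bounded in $N$. Also $\|\nabla_y\cK_N\|_1\le Cr/\gamma$. Applying \eqref{H1} to translates of $\cK_N$ gives
\[
-\partial_t(\cK_N*u)=\partial_x\cK_N*f(u)+\nabla_y\cK_N*\big(\sqrt{\chi(u)}\,V\big)+O\big([\cK_N]_N*\cE\big).
\]
On the support of $\psi$, the first term is bounded. The second has $L^2$ norm at most $Cr/\gamma$, and the third tends to zero in $L^1$. So the right side of \eqref{H2} vanishes if we let $N\to\infty$ and then $A\to\infty$. On the left side, the transverse terms and those involving derivatives of $\psi$ are $O(r/\gamma)$. Hence
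\[
\liminf_N\int\psi\,\big(s(u)\;\partial_x\cK_N*f(u)-q_s(u)\;\partial_x\cK_N*u\big)\ge-Cr/\gamma .
\]
The mollifier $\theta_N$ extends over $O(N^{1/4}+\gamma\sqrt N)$ lattice steps. By \eqref{grad}, we can therefore replace $\partial_x\cK_N$ by $\delta_0-\beta_r$ at a cost of $C(N^{-1/4}+\gamma)$. The integral then becomes an average over pairs of points $(t,x,y)$, $(t,x+h,y)$. Symmetrizing in the two points costs $O(r)$, and gives
\[
\limsup_N\iint\psi\,\beta_r(h)\,T_s\big(u(t,x,y),u(t,x+h,y)\big)\le C(\gamma+r/\gamma).
\]
Take $\gamma=\sqrt r$. The positivity of $T_s$ off the diagonal shows that
\[
\lim_{r\to0}\limsup_N\int\psi\,|u-\beta_r*u|=0 .
\]
Translations in $y$ are controlled by \eqref{grad}. So $u$ is approximated in $L^1_{loc}$, uniformly as $N\to\infty$, by its convolutions with fixed smooth kernels in $(x,y)$. Such convolutions are equicontinuous in time by \eqref{H1}, hence precompact. Since $u$ is bounded, the lemma follows.
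\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mult}]
Define $b=\tilde S'-aS'$, $c(k)=\tilde S(k)-a(k)S(k)-kb(k)$ and $e=q_{\tilde S}-aq_S-bf$. Then put
\[
\mathsf F(u,k)=a(k)S(u)+b(k)u+c(k),\qquad\mathsf G(u,k)=a(k)q_S(u)+b(k)f(u)+e(k),
\]
so that $\mathsf F(u,u)=\tilde S(u)$ and $\mathsf G(u,u)=q_{\tilde S}(u)$. Differentiating, we find $b'=-a'S'$ and
\[
\partial_k\mathsf F=a'(k)\,S(u|k),\qquad\partial_k\mathsf G=a'(k)\,q(u|k),
\]
where
\begin{align*}
S(u|k)&=S(u)-S(k)-S'(k)(u-k)\ge0,\\
q(u|k)&=q_S(u)-q_S(k)-S'(k)\big(f(u)-f(k)\big).
\end{align*}
In particular $b,c,e$ are $C^2$ on $[0,1]$, being constant near the endpoints. Write $J=\sqrt{\chi(u)}\,V$ and $J_S=S^\flat(u)V$. By the chain rule, $\nabla_yu$ and $\nabla_yS(u)=2S^\flat(u)\nabla_y\vartheta(u)$ belong to $L^2$. Where $0<u<1$ we have $J_S=S'(u)J$ and $\nabla_yS(u)=S'(u)\nabla_yu$.

Fix $\Phi\ge0$. Let $k(t,x,y)\in[0,1]$ be of class $H^1$ near the support of $\Phi$, with initial trace $k_0$. Test the inequality for $S$ with $a(k)\Phi$, and the conservation law with $b(k)\Phi$. This is allowed by density, as all the fluxes are in $L^2$. Add the identity $\int_\cO\big(\partial_t(c(k)\Phi)+\partial_x(e(k)\Phi)\big)+\int_Uc(k_0)\Phi(0)=0$. The result is
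\begin{equation}\label{key}
\begin{aligned}
0\le{}&\int_\cO\Big(\mathsf F(u,k)\partial_t\Phi+\mathsf G(u,k)\partial_x\Phi+\big(a(k)J_S+b(k)J\big)\cdot\nabla_y\Phi\Big)\\
&+\int_U\big(\mathsf F(u_0,k_0)+a(k_0)\beta\big)\Phi(0)\\
&+\int_\cO\Phi\,a'(k)\Big(S(u|k)\,\partial_tk+q(u|k)\,\partial_xk+\big(J_S-S'(k)J\big)\cdot\nabla_yk\Big).
\end{aligned}
\end{equation}
If $k\to u$ and $k_0\to u_0$ in measure, the first two lines converge to $\mathcal D_{\tilde S}(\Phi)+\int a(u_0)\beta\,\Phi(0)$. It remains to choose the approximation so that the last line is non-positive in the limit.

Suppose that $a'\le0$. Let $\zeta\in C_c^\infty(-R,R)$, with $0\le\zeta\le1$, be equal to one near the support of $\Phi$. For a function $w$ define the one-sided average
\[
\bar w(t,x,y)=\frac1r\int_0^\infty e^{-h/r}\,(\zeta w)(t,x-h,y)\,dh ,
\]
and write $\bar f$ for the average of $f(u)$. Jensen's inequality and $f(0)=0$ give $\bar f\ge f(\bar u)$. Near the support of $\Phi$ we have, as $r\to0$,
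\begin{equation}\label{relax}
\partial_x\bar u=\frac{u-\bar u}r,\qquad\partial_t\bar u=-\frac{f(u)-\bar f}r-\nabla_y\cdot\bar J+o(1),\qquad\bar u(0)=\overline{u_0}.
\end{equation}
The term $o(1)$ comes from $\zeta'f(u)$ and is uniformly small.

Take for $k$ a mollification of $\bar u$ in $y$, which is in $H^1$ by \eqref{relax}. In \eqref{key}, integrate the term containing $\nabla_y\cdot\bar J$ by parts, and then remove the mollification. Up to $o(1)$, the last line of \eqref{key} becomes
\begin{align*}
&\frac1r\int_\cO\Phi\,a'(\bar u)\Big(T_S(u,\bar u)+\big(\bar f-f(\bar u)\big)S(u|\bar u)\Big)\\
&\qquad+\int_\cO\bar J\cdot\nabla_y\big(\Phi\,a'(\bar u)S(u|\bar u)\big)+\int_\cO\Phi\,a'(\bar u)\big(J_S-S'(\bar u)J\big)\cdot\nabla_y\bar u .
\end{align*}
The first integral is non-positive. As $r\to0$ we have $\bar u\to u$, $\bar J\to J$ and $\nabla_y\bar u\to\nabla_yu$ in $L^2$ near the support of $\Phi$. Moreover $a'$ has compact support in $(0,1)$, and
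\[
\nabla_yS(u|\bar u)=\nabla_yS(u)-S'(\bar u)\nabla_yu-S''(\bar u)(u-\bar u)\nabla_y\bar u .
\]
By dominated convergence, $\nabla_y\big(\Phi\,a'(\bar u)S(u|\bar u)\big)$ and $\Phi\,a'(\bar u)(J_S-S'(\bar u)J)$ both tend to zero in $L^2$. So the other two integrals vanish in the limit, which proves the lemma in this case.

If $a'\ge0$, average over $x+h$ instead of $x-h$. This reverses the sign of both terms with denominator $r$ in \eqref{relax}, so the term of order $1/r$ is again non-positive. The rest of the argument is unchanged.
\end{proof}

\end{document}
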